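\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}

\title[Sharp exponents near the top of the spectrum]{Sharp exponents for spectral non-concentration \\ near the top}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

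\begin{abstract}
Fraczyk, Hayes, Sudan, and Zhao showed that the spectral distribution of an infinite regular unimodular expander has mass $O(\theta^c)$ within distance $\theta$ of its top, with an exponent $c$ that tends to zero with the spectral gap. We find the optimal exponent. For $d$-regular unimodular random graphs of spectral radius at most $(d-1)^s+(d-1)^{1-s}$, where $1/2\le s<1$, it equals $\min\{3/2,\,2/(4s-1)\}$. In particular it always exceeds $2/3$. This determines the best general bound on return probabilities. When no spectral gap is assumed, the optimal exponent is $2/9$. Both upper bounds also hold for finite graphs. Finally, we prove non-concentration for stationary random graphs, which was left as an open problem.
\end{abstract}

\maketitle

\section{Introduction}

How much of the spectrum of a large connected graph of bounded degree can lie near the top? Jiang, Tidor, Yao, Zhang, and Zhao \cite{JTYZZ} met this question in their work on equiangular lines, and proved that the proportion is small. Fraczyk, Hayes, Sudan, and Zhao \cite{FHSZ} carried the result over to infinite unimodular random graphs. If such a graph has spectral distribution $\mu_G$ and spectral radius $\rho$, then
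\begin{equation}\label{eq:log}
\mu_G[(1-\theta)\rho,\rho]\lesssim 1/\log(1/\theta).
\end{equation}
For irregular finite graphs, Haiman, Schildkraut, Zhang, and Zhao \cite{HSZZ} showed that this logarithmic rate is the right one. Regular graphs behave better, and for them the question amounts to finding the polynomial correction to the exponential decay of return probabilities.

\begin{theorem}[{\cite[Theorem 2.5]{FHSZ}}]\label{thm:old}
An infinite $d$-regular unimodular random graph with spectral radius $\rho<d$ satisfies $\mu_G[(1-\theta)\rho,\rho]\lesssim_{d,\rho,\eps}\theta^{\frac{\log d}{\log\rho}-1-\eps}$ for every $\eps>0$.
\end{theorem}

This exponent is less than $1$, and it tends to $0$ as $\rho\to d$. By comparison, the $d$-regular tree has exponent $3/2$ \cite{Kes}. Our main result gives the optimal exponent. For $1/2\le s\le1$, let
\[
\rho_s=(d-1)^s+(d-1)^{1-s}\qquad\text{and}\qquad\alpha(s)=\min\Big\{\frac32,\ \frac{2}{4s-1}\Big\}.
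\]
As $s$ increases, $\rho_s$ runs through $[2\sqrt{d-1},d]$, which contains the spectral radius of every infinite $d$-regular graph.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $1/2\le s<1$. Every infinite $d$-regular unimodular random graph with spectral radius $\rho\le\rho_s$ satisfies
\[
\mu_G[(1-\theta)\rho,\rho]\lesssim_{d,s,\eps}\theta^{\alpha(s)-\eps}\qquad\text{for all }0<\theta<1\text{ and }\eps>0.
\]
Conversely, one such graph has $\mu_G[(1-\theta)\rho,\rho]=\theta^{\alpha(s)+o(1)}$ as $\theta\to0$.
\end{theorem}

There is thus a transition at $s=7/12$. Up to that point the tree is extremal. Beyond it, the extremal graphs have spectral radius exactly $\rho_s$ and consist of sparse, weakly interacting traps.

Although $\alpha(s)>2/3$, the implied constant deteriorates as the gap closes. A polynomial bound nevertheless holds with no assumption on the gap.

\begin{theorem}\label{thm:nogap}
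Let $d\ge3$. Every infinite connected $d$-regular unimodular random graph with spectral radius $\rho$ satisfies
\[
\mu_G[(1-\theta)\rho,\rho]\lesssim_{d,\eps}\theta^{2/9-\eps}\qquad\text{for all }0<\theta<1\text{ and }\eps>0.
\]
The number $2/9$ cannot be increased.
\end{theorem}

The closest earlier result is due to McKenzie, Rasmussen, and Srivastava \cite{MRS}. It concerns finite graphs and corresponds to the exponent $1/5$. We give finite versions of both upper bounds in Section~\ref{sec:bounds}.

Next let $p_{2n}$ be the probability, averaged over the graph, that simple random walk is back at the root after $2n$ steps. For non-amenable groups, Chatterji, Pittet, and Saloff-Coste proved $p_{2n}\lesssim(\rho/d)^{2n}n^{-1}$; see \cite[Section 8]{FHSZ}, which raises the question of extending their argument to unimodular random graphs. The stronger correction $n^{-3/2}$ holds for non-elementary hyperbolic groups \cite{Gou} and for nonunimodular transitive graphs \cite{Tang}.

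\begin{corollary}[Return probabilities]\label{cor:return}
In the setting of Theorem~\ref{thm:main},
\[
p_{2n}\lesssim_{d,s,\eps}(\rho/d)^{2n}n^{-\alpha(s)+\eps},
\]
and $\alpha(s)$ cannot be increased. In particular, the bound $p_{2n}\lesssim(\rho/d)^{2n}n^{-1}$ holds when $\rho<\rho_{3/4}$, and for every $\rho\in(\rho_{3/4},d)$ it fails for some graph of spectral radius $\rho$.
\end{corollary}

Our last result goes beyond unimodularity. A random rooted graph is \emph{stationary} if its law does not change when the root moves to a uniformly random neighbor \cite{BC}. Extending \eqref{eq:log} to this setting is posed as an open problem in \cite{FHSZ}.

\begin{theorem}[Stationary random graphs]\label{thm:stationary}
Let $(G,o)$ be an infinite connected stationary random graph with degrees at most $\Delta$ and edge weights in $[w_{\min},w_{\max}]\subset(0,\infty)$. Let $x>0$ and $0<\theta<1/2$. Then
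\[
\mu_G[(1-\theta)x,x]\lesssim_{\Delta,w_{\max}/w_{\min}}\frac1{\log(1/\theta)}\quad\text{whenever }\mu_G(x,\infty)\le e^{-1/\theta}.
\]
\end{theorem}

Let us explain informally where $\alpha(s)$ comes from. Place one trap with eigenvalue $\rho_s$ in each cell of volume $V$ in a tree-like graph. Its eigenfunction has size $V^{-s}$ on the boundary of the cell, so it interacts with $V$ neighboring traps with strength $V^{-2s}$ each. When the cells form a tree, these interactions have operator norm about $V^{1/2-2s}$. Hence spectral mass $1/V$ fits in a window of that width.

The earlier upper bounds delete a sparse set of vertices and apply interlacing. We instead prove two inequalities for the Green function just above the top of the spectrum. The first uses a flow built from two Green functions, and controls their $\ell^p$ norms for $p>2$. The second counts triangles, and passes from $p>2$ to $p=2$. It compares the same two sums as the differential inequality of Gou\"ezel and Lalley \cite{GL,Gou} for hyperbolic groups, but needs no geometric assumption. We apply both inequalities on a carefully chosen set of vertices, which plays the role of the set of traps.

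\emph{Notation and definitions.}
Graphs are simple unless we say otherwise. We write $A_G$ for the adjacency operator, $\mu_v$ for its spectral measure at $1_v$, and $\mu_G=\EE\mu_o$. The normalized operator $D_G^{-1/2}A_GD_G^{-1/2}$ is $\wt A_G$, and its spectral distribution is $\wt\mu_G$. The spectral radius of a random graph is the essential supremum of $\norm{A_G}$. The ball of radius $r$ about $v$ is $B(v,r)$. We set $q=d-1$. Subscripts on $\lesssim$ list the parameters on which the implied constant may depend.

\subsection*{Organization}
Section~\ref{sec:bounds} contains the quantitative statements, and Section~\ref{sec:green} introduces the Green function. The two inequalities are proved in Sections~\ref{sec:flow} and~\ref{sec:triangle} and combined in Section~\ref{sec:upper}. Section~\ref{sec:lower} constructs the extremal graphs. Section~\ref{sec:stationary}, on stationary graphs, can be read independently.

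\section{Quantitative bounds}\label{sec:bounds}

A finite graph with a uniform root is unimodular, so the next two theorems cover finite and infinite graphs at once. For $0<\theta<1/2$, put $\omega(\theta)=\exp(-\theta^{-1}\log^3(1/\theta))$.

\begin{theorem}[Regular expanders]\label{thm:regular}
Let $(G,o)$ be a $d$-regular unimodular random graph with $d\ge3$. Let $1/2\le s<1$, $1\le x\le\rho_s$, and $\eps>0$. Then
\[
\mu_G[(1-\theta)x,x]\lesssim_{d,s,\eps}\theta^{\alpha(s)-\eps}\quad\text{whenever }\mu_G(x,\infty)\le\omega(\theta).
\]
\end{theorem}

For the normalized operator we do not need regularity.

\begin{theorem}[Bounded degree graphs]\label{thm:walk}
Let $(G,o)$ be a connected unimodular random graph with degrees at most $d$ and at least $1/\theta$ vertices. Let $1/d\le x\le1$ and $\eps>0$. Then
\[
\wt\mu_G[(1-\theta)x,x]\lesssim_{d,\eps}\theta^{-\eps}\min\Big\{\theta^{2/9},\ \frac{\theta^{2/3}}{1-x}\Big\}\quad\text{whenever }\wt\mu_G(x,\infty)\le\omega(\theta).
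\]
\end{theorem}

For example, let $G$ be connected with $n$ vertices, let $x$ be its second eigenvalue, and take $\theta=(\log\log n)^3/\log n$. Then $\wt A_G$ has at most $n/(\log n)^{2/9-o(1)}$ eigenvalues in $[(1-\theta)x,x]$. The bound in \cite{MRS} is $n/(\log n)^{1/5-o(1)}$, for a slightly shorter window. For expanders we get $n/(\log n)^{2/3-o(1)}$.

\begin{theorem}[Lower bounds]\label{thm:lower}
Let $d\ge3$.
\begin{enumerate}
\item[(a)] For every $1/2<s<1$ there is an infinite connected $d$-regular unimodular random graph with $\norm{A_G}=\rho_s$ almost surely and $\mu_G[(1-\theta)\rho_s,\rho_s]\ge\theta^{2/(4s-1)+o(1)}$ as $\theta\to0$.
\item[(b)] For every $0<\theta<1/2$ there is an infinite connected $d$-regular unimodular random graph whose spectral radius $\rho$ satisfies $\mu_G[(1-\theta)\rho,\rho]\gtrsim_d\theta^{2/9}$.
\end{enumerate}
\end{theorem}

Taking $x$ to be the spectral radius, these three theorems and the example of the tree give Theorems~\ref{thm:main} and~\ref{thm:nogap}.

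\section{Unimodular random graphs and the Green function}\label{sec:green}

We recall what we need from \cite{AL}. A random rooted graph $(G,o)$ is \emph{unimodular} if it obeys the \emph{mass transport principle}
\[
\EE\sum_v m(G,o,v)=\EE\sum_v m(G,v,o)
\]
for all nonnegative Borel functions $m$ of doubly rooted graphs. Sets, functions, and operators are \emph{invariant} if they are defined measurably from $G$ in a way that respects isomorphisms. On bounded invariant operators, $\tau(M)=\EE\ang{1_o,M1_o}$ is a trace. An invariant vertex set $T$ has density $\pi(T)=\PP(o\in T)$. For an invariant function $f$ we write $\norm f_{L^\beta}=(\EE\abs{f(o)}^\beta)^{1/\beta}$.

The following conventions apply through Section~\ref{sec:upper}. Let $A=d\wt A_G$, which equals $A_G$ in the regular case. Then $\norm A\le d$, and $1\le A(u,v)\le d$ on edges. We write $\mu_v$ and $\mu=\EE\mu_o$ for the spectral measures of $A$. After rescaling $x$ in Theorem~\ref{thm:walk}, we have in both theorems
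\[
1\le x\le d\qquad\text{and}\qquad\mu(x,\infty)\le\omega(\theta).
\]
Fix $0<\delta<1/100$ and let $p=2+\delta$. Implied constants may depend on $d$, $\delta$, and, in Theorem~\ref{thm:regular}, on $s$. We may assume that $\theta$ is small in terms of these. We write $X\lessapprox Y$ if $X\lesssim\theta^{-C\delta}Y$ for an absolute constant $C$. A quantity is \emph{negligible} if it is $O(\theta^m)$ for every fixed $m$.

Let $z=(1+\theta)x$, and let $L$ be the least odd integer exceeding $\theta^{-1}\log^2(1/\theta)$. Define
\[
K=\theta\sum_{j=0}^{L-1}(A/z)^j,\qquad Q=(A/z)^L,\qquad \bar K=K+KQ=\theta\sum_{j=0}^{2L-1}(A/z)^j.
\]
Thus $K$ is a truncated and rescaled Green function. All three matrices are symmetric with nonnegative entries, and $K(v,v)\ge\theta$. Since $L$ is odd, $K$ is positive semidefinite. Also
\begin{equation}\label{eq:AK}
AK=zK-z\theta I+z\theta Q.
\end{equation}
The polynomial defining $K$ is bounded below by a positive constant on $[(1-\theta)x,x]$, so
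\begin{equation}\label{eq:goal}
\mu[(1-\theta)x,x]\lesssim\tau(K^2).
\end{equation}

\begin{lemma}[Moment bounds]\label{lem:moments}
Fix an even integer $m\ge2$. Then $\tau(K^m)$ and $\tau(\bar K^m)$ are $O_m(1)$, while $\tau(Q^m)$, $\tau((KQ)^m)$, and $\mu\{\lambda:\abs\lambda>(1+\theta/2)x\}$ are negligible.
\end{lemma}

\begin{proof}
The odd moments of $\mu$ are nonnegative. So for odd $j$ with $d^j\omega(\theta)\le1$,
\[
\int\abs\lambda^j\,d\mu\le2\int_{\lambda>0}\lambda^j\,d\mu\le4x^j.
\]
By H\"older's inequality, $\int\abs\lambda^j\,d\mu\le4x^j$ holds for all smaller exponents as well, and so for all $j\le2mL$ once $\theta$ is small. Hence $(\lambda/z)^j$ has norm at most $4(1+\theta)^{-j}$ in $L^m(\mu)$ for $j\le2L$. Since $(1+\theta/2)^{-L}$ is negligible, the claims follow from the triangle inequality and Markov's inequality.
\end{proof}

We will use the lemma together with Jensen's inequality $\EE\norm{M1_o}_2^m\le\tau(M^m)$ for self-adjoint $M$.

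For an invariant set $T$ and $\kappa\in\{2,p\}$, define
\[
f_T(v)=\Big(\sum_{a\in T}K(v,a)^p\Big)^{1/p}\qquad\text{and}\qquad\Psi_\kappa(T)=\EE\Big[1_{o\in T}\sum_{a\in T}K(o,a)^\kappa\Big].
\]
Note that $f_T$ is defined at every vertex of $G$. The diagonal terms, H\"older's inequality, and Lemma~\ref{lem:moments} give
\begin{equation}\label{eq:crude}
\theta^\kappa\pi(T)\le\Psi_\kappa(T)\lesssim\pi(T)^{1-\delta}.
\end{equation}
Since $\Psi_2(T)=\tau\big((K^{1/2}1_TK^{1/2})^2\big)$, the triangle inequality shows that for disjoint $T'$ and $T''$,
\begin{equation}\label{eq:subadd}
\Psi_2(T'\cup T'')^{1/2}\le\Psi_2(T')^{1/2}+\Psi_2(T'')^{1/2}.
\end{equation}

\section{The flow inequality}\label{sec:flow}

By \eqref{eq:AK}, each column $\phi$ of $K$ satisfies $A\phi\le z\phi$ up to a small error. In this section we show that the norm $f_T$ nearly inherits this property.

\begin{proposition}\label{prop:flow}
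Let $T$ be an invariant set with $\pi(T)\ge\theta^3$, and let $g=(Af_T-zf_T)_+$. Then
\[
\EE\, g(o)^{2p}\lesssim\theta^p\log(1/\theta)\,\Psi_p(T).
\]
\end{proposition}

For vertices $a,b$ and $y>0$, consider the Wronskian and the level set
\[
W_{ab}(v,u)=K(v,a)K(u,b)-K(v,b)K(u,a),\qquad S_{ab}(y)=\{v:K(v,a)>yK(v,b)\}.
\]
Let $\partial S_{ab}(y)$ be the set of directed edges $(v,u)$ with $v\in S_{ab}(y)$ and $u\notin S_{ab}(y)$. On these edges $W_{ab}\ge0$.

\begin{lemma}[Flux through a level set]\label{lem:flux}
We have $\sum_{(v,u)\in\partial S_{ab}(y)}W_{ab}(v,u)\le z\theta\bar K(a,b)$.
\end{lemma}

\begin{proof}
By \eqref{eq:AK},
\begin{align*}
\sum_uA(v,u)W_{ab}(v,u)&=z\theta\big[K(v,a)(Q(v,b)-1_{v=b})-K(v,b)(Q(v,a)-1_{v=a})\big]\\
&\le z\theta\big[K(v,a)Q(v,b)+K(v,b)1_{v=a}\big].
\end{align*}
Sum over $v$ in the finite set $S_{ab}(y)$. The right side sums to at most $z\theta\bar K(a,b)$. On the left, internal edges cancel by antisymmetry, and the other edges have $A(v,u)\ge1$.
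\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Write $f=f_T$, $F(v)=(K(v,a))_{a\in T}\in\ell^p(T)$, and $e(v)=z\theta\norm{Q1_v}_2$. By \eqref{eq:AK},
\begin{equation}\label{eq:super}
\sum_uA(v,u)F(u)\le zF(v)+z\theta\,(Q(v,a))_{a\in T}\qquad\text{coordinatewise},
\end{equation}
and the last term has $\ell^p$ norm at most $e(v)$.

Call $v$ \emph{active} if $g(v)\ge\theta^{10}$, $e(v)\le\theta^{11}$, and $\norm{K1_u}_2\le\theta^{-1}$ for all $u\in B(v,1)$. By Lemma~\ref{lem:moments} and mass transport, the last two conditions fail at $o$ with negligible probability, and $g(o)$ has bounded moments. So inactive roots contribute $O(\theta^{40})$ to $\EE g(o)^{2p}$. This is acceptable, since $\theta^p\Psi_p(T)\ge\theta^9$.

Let $N=100/\delta$ and $J=[\theta^{N+2},\theta^{-N-2}]$. We claim that every active $v$ satisfies
\begin{equation}\label{eq:active}
g(v)^{2p}\lesssim\sum_{u\sim v}\sum_{a,b\in T}\int_J1_{(v,u)\in\partial S_{ab}(y)}\abs{W_{ab}(v,u)}^p\,\frac{dy}y.
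\end{equation}
Granting this, transport the terms on the right from $v$ to $a$. By Lemma~\ref{lem:flux}, their expected total is at most
\[
\EE\Big[1_{o\in T}\sum_{b\in T}\big(z\theta\bar K(o,b)\big)^p\Big]\int_J\frac{dy}y\lesssim\theta^p\log(1/\theta)\Psi_p(T).
\]
Here we replaced $\bar K$ by $K$ using Lemma~\ref{lem:moments}. This proves the proposition.

It remains to prove \eqref{eq:active}. By \eqref{eq:super}, every neighbor $u$ of $v$ has $f(u)\le zf(v)+e(v)$. Since $e(v)\le\theta g(v)$, it follows that $g(v)\lesssim f(v)$ and $f(u)\lesssim f(v)$.

Put $X=F(v)$, and let $\chi$ be the nonnegative functional of norm one on $\ell^p(T)$ with $\chi(X)=f(v)$. Applying $\chi$ to \eqref{eq:super} gives
\[
\sum_uA(v,u)\big(f(u)-\chi(F(u))\big)\ge g(v)-e(v)\ge g(v)/2.
\]
So for some neighbor $u$, the vector $Y=F(u)$ has $\norm Y_p-\chi(Y)\gtrsim g(v)$. Abbreviate $W_{ab}=W_{ab}(v,u)=X_aY_b-X_bY_a$. By H\"older's inequality,
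\begin{equation}\label{eq:wedge}
\Big(\sum_{a,b\in T}\abs{W_{ab}}^p\Big)^{1/p}\ge\norm{\chi(X)Y-\chi(Y)X}_p\ge f(v)\big(\norm Y_p-\chi(Y)\big)\gtrsim f(v)g(v).
\end{equation}

Let $\sigma=c\,g(v)/f(v)\le1/2$, where $c>0$ is a small constant. We discard two kinds of pairs $(a,b)$.
\begin{enumerate}
\item[(i)] Pairs with $\abs{W_{ab}}\le\sigma(X_aY_b+X_bY_a)$. On these, $W$ has $\ell^p$ norm at most $2\sigma f(v)f(u)\lesssim c f(v)g(v)$.
\item[(ii)] Pairs with $X_a,Y_a<\theta^N$ or $X_b,Y_b<\theta^N$. Since $\norm X_2,\norm Y_2\le\theta^{-1}$, on these $W$ has $\ell^p$ norm at most $4\theta^{N\delta/p-2}\le4\theta^{31}$, whereas $f(v)g(v)\gtrsim\theta^{20}$.
\end{enumerate}
Thus the lower bound in \eqref{eq:wedge} still holds for the remaining pairs. By antisymmetry, we may keep only those with $W_{ab}>0$.

For such a pair, $(v,u)\in\partial S_{ab}(y)$ whenever $Y_a/Y_b\le y<X_a/X_b$, where the right endpoint may be infinite. As the pair is not of kind (i), this interval has $dy/y$ measure at least $\sigma$. As it is not of kind (ii), the right endpoint is at least $\theta^{N+1}$ and the left endpoint is at most $\theta^{-N-1}$. So the interval meets $J$ in measure at least $\sigma$. The right side of \eqref{eq:active} is therefore
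\[
\gtrsim\sigma f(v)^pg(v)^p\gtrsim f(v)^{p-1}g(v)^{p+1}\gtrsim g(v)^{2p}.\qedhere
\]
\end{proof}

\section{Counting triangles}\label{sec:triangle}

The flow inequality loses control of very small entries of $K$, which is why it needs $p>2$. These entries may carry most of $\tau(K^2)$, as they do on a tree. The next result bounds their total contribution.

\begin{proposition}\label{prop:triangle}
Let $T$ be an invariant set with $\pi(T)\ge\theta^3$, and let $2\le\kappa\le3-\delta$. Suppose that $\sum_{a\in T}K(w,a)^\kappa\le t^\kappa$ for every $w\in T$. Then
\[
\Psi_2(T)\lessapprox\pi(T)\,t^{3/2}.
\]
\end{proposition}

We begin with a first-entrance decomposition.

\begin{lemma}[Passing through a set]\label{lem:capacity}
In this setting, let $S\subseteq T$ be finite and nonempty. If $K(a,w)\ge k_a>0$ and $K(b,w)\ge k_b>0$ for all $w\in S$, then $t\bar K(a,b)\ge k_ak_b\abs S^{1/\kappa}$.
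\end{lemma}

\begin{proof}
Weight each walk by the product of the entries of $A/z$ along it. For $w\in S$, let $H(w)$ be the total weight of walks of length less than $L$ from $a$ to $w$ that meet $S$ only at their last vertex. Splitting walks at their first visit to $S$ and using H\"older's inequality,
\[
k_a\abs S\le\sum_{w'\in S}K(a,w')\le\sum_{w\in S}H(w)\sum_{w'\in S}K(w,w')\le t\abs S^{1-1/\kappa}\sum_{w\in S}H(w).
\]
The same splitting gives $\bar K(a,b)\ge\sum_{w\in S}H(w)K(w,b)\ge k_b\sum_{w\in S}H(w)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangle}]
We first show that for all vertices $a,b,c$,
\begin{equation}\label{eq:tripod}
\sum_{w\in T}K(w,a)^2K(w,b)^2K(w,c)^2\lesssim Z,\qquad\text{where }Z=t^3\bar K(a,b)\bar K(b,c)\bar K(c,a).
\end{equation}
Group the nonzero terms according to the powers of two $k_a,k_b,k_c$ with $k_a\le K(w,a)<2k_a$, and likewise for $b$ and $c$. For a nonempty group $S$, let
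\[
y_1=\frac{k_ak_b}{t\bar K(a,b)},\qquad y_2=\frac{k_bk_c}{t\bar K(b,c)},\qquad y_3=\frac{k_ck_a}{t\bar K(c,a)}.
\]
Lemma~\ref{lem:capacity} gives $y_i\le\abs S^{-1/\kappa}\le1$. So the group contributes at most
\[
64\abs Sy_1y_2y_3Z\le64(y_1y_2y_3)^{1-\kappa/3}Z.
\]
Distinct groups have distinct triples $(y_1,y_2,y_3)$, and each $y_i$ lies in a fixed geometric progression of ratio $2$. Summing three geometric series proves \eqref{eq:tripod}.

Now sum over $a,b,c\in T$ and transport mass from $w$ to $a$. With $M=1_T\bar K1_T$, Jensen's inequality gives
\[
\frac{\Psi_2(T)^3}{\pi(T)^2}\le\EE\Big[1_{o\in T}\Big(\sum_{a\in T}K(o,a)^2\Big)^3\Big]\lesssim t^3\tau(M^3).
\]
For even $m\ge4$ we have $\tau(M^3)\le\theta^{-\delta}\tau(M^2)+\theta^{\delta(m-3)}\tau(M^m)$, and $\tau(M^m)\le\tau(\bar K^m)$ because entries are nonnegative. Take $m$ large. Since $\Psi_2(T)\ge\theta^5$, Lemma~\ref{lem:moments} yields $\tau(M^3)\lesssim\theta^{-\delta}\Psi_2(T)$, and the result follows.
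\end{proof}

\section{Proof of the upper bounds}\label{sec:upper}

To combine the two inequalities, we need a set $T$ on which $f_T$ has a single typical size.

\begin{lemma}[Selecting the traps]\label{lem:select}
Let $T_0$ be an invariant set with $\pi(T_0)\ge1/2$. There are invariant sets $T'\subseteq T\subseteq T_0$ and a number $t$ such that
\begin{enumerate}
\item[(a)] $\pi(T')\ge\theta^3$ and $\Psi_2(T_0)\lessapprox\Psi_2(T')$;
\item[(b)] $f_T\le t$ on $T'$, and $\theta\le t\lessapprox1$;
\item[(c)] $\Psi_p(T)\le\pi(T)t^p$, and $\norm{f_T}_{L^\beta}\gtrsim\pi(T)^{1/\beta}t$ for $1\le\beta\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each invariant $T\subseteq T_0$ of positive density the score $\Psi_2(T)/(\pi(T)\Psi_p(T))^\delta$. By \eqref{eq:crude}, the scores are bounded for fixed $\theta$. Choose $T$ whose score is at least half the supremum. Let
\[
M=8^{1/\delta},\qquad t^p=M\Psi_p(T)/\pi(T),\qquad T'=\{v\in T:f_T(v)\le t\}.
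\]
By Markov's inequality, $\pi(T\setminus T')\le\pi(T)/M$. Comparing scores gives
\[
\Psi_2(T\setminus T')\le2M^{-\delta}\Psi_2(T)=\Psi_2(T)/4.
\]
Hence $\Psi_2(T')\ge\Psi_2(T)/4$ by \eqref{eq:subadd}. Comparing the scores of $T'$ and $T$ now gives $\Psi_p(T')\ge\Psi_p(T)/M$. Therefore
\[
t^{p-\beta}\,\EE f_T(o)^\beta\ge\Psi_p(T')\ge\pi(T)t^p/M^2,
\]
which proves (c).

The score of $T'$ is at least one eighth of the score of $T_0$. So by \eqref{eq:crude},
\[
\pi(T')^{1-\delta}\gtrsim\Psi_2(T')\gtrsim\Psi_2(T_0)\big(\theta^3\pi(T')^2\big)^\delta\gtrsim\theta^{2+3\delta}\pi(T')^{2\delta}.
\]
This forces $\pi(T')\ge\theta^3$, and then the middle inequality completes (a). Finally, \eqref{eq:crude} gives $\theta^p\le t^p\lesssim\pi(T)^{-\delta}$, which proves (b).
\end{proof}

The parameter $s$ enters only through the next lemma.

\begin{lemma}[Comparison with the tree]\label{lem:tree}
Suppose that $G$ is $d$-regular, $x\le\rho_s$, and $1/\beta=s+\delta<1$. If $f,g\ge0$ are bounded invariant functions with $Af\le zf+g$, then $\norm f_{L^\beta}\lesssim\norm g_{L^\beta}$.
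\end{lemma}

\begin{proof}
Let $\TT$ be the $d$-regular tree, and let $N_j=\norm{A_\TT^j1_o}_\beta$. Put $s'=s+\delta/2$. The radial function $\varphi$ on $\TT$ with $\varphi(o)=1$ and $A_\TT\varphi=\rho_{s'}\varphi$ is a linear combination of $q^{-s'r}$ and $q^{-(1-s')r}$, where $r$ is the distance to $o$. Since $1/2<s'<1/\beta$, it lies in the dual of $\ell^\beta$. Thus $\rho_{s'}^j=\ang{A_\TT^j1_o,\varphi}\lesssim N_j$, and we may fix $j$ with $N_j\ge3\rho_s^j$.

Lift $f$ to a function $\hat f$ on the universal cover $\TT$ of $G$. By mass transport along non-backtracking walks, the average of $\hat f^\beta$ over any sphere about the root has expectation $\EE f(o)^\beta$. As $\beta\ge1$,
\[
\EE\big(A^jf(o)\big)^\beta\ge\EE\sum_{v\in\TT}A_\TT^j(o,v)^\beta\hat f(v)^\beta=N_j^\beta\,\EE f(o)^\beta.
\]
On the other hand, $A^jf\le z^jf+\sum_{i<j}z^{j-1-i}A^ig$. Here $z^j\le2\rho_s^j$ for small $\theta$, and $\norm{A^ig}_{L^\beta}\le d^i\norm g_{L^\beta}$. Taking norms proves the lemma.
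\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $\delta<1-s$ and $1/\beta=s+\delta$. Apply Lemma~\ref{lem:select} to $T_0=V(G)$. Write $\pi=\pi(T)$ and $g=(Af_T-zf_T)_+$. By Lemma~\ref{lem:tree} and Proposition~\ref{prop:flow},
\[
\pi^{s+\delta}t\lesssim\norm{f_T}_{L^\beta}\lesssim\norm g_{L^{2p}}\lesssim\big(\theta^p\log(1/\theta)\,\pi t^p\big)^{1/(2p)}.
\]
Since $\pi\ge\theta^3$, this gives $t\lessapprox\theta\pi^{1/2-2s}$. Now apply Proposition~\ref{prop:triangle} to $T'$ with $\kappa=p$. Writing $\alpha=\alpha(s)$ and using $t\lessapprox1$, we get
\[
\tau(K^2)\lessapprox\Psi_2(T')\lessapprox\pi t^{3/2}\lessapprox\pi t^\alpha\lessapprox\theta^\alpha\pi^{1-\alpha(4s-1)/2}\le\theta^\alpha.
\]
The theorem follows from \eqref{eq:goal} on taking $\delta$ small in terms of $\eps$.
\end{proof}

For Theorem~\ref{thm:walk} we use a standard estimate; compare Lyons and Oveis Gharan \cite{LOG}.

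\begin{lemma}\label{lem:sqrt}
If $G$ is connected with at least $1/\theta$ vertices, then $\mu_v[(1-y)d,d]\lesssim\sqrt y$ for every vertex $v$ and every $y\ge\theta$.
\end{lemma}

\begin{proof}
Unless this mass is zero, the corresponding spectral subspace contains a unit vector $\psi$ with $\psi(v)^2=\mu_v[(1-y)d,d]$. The function $\phi=\psi/\sqrt{\deg}$ satisfies $\sum_{uw\in E(G)}(\phi(u)-\phi(w))^2\le y$. Take a connected set of $m=\lceil y^{-1/2}\rceil$ vertices containing $v$. One of them has $\abs\phi\le m^{-1/2}$. By Cauchy--Schwarz along a path, $\abs{\phi(v)}\le m^{-1/2}+\sqrt{my}\lesssim y^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
Recall that $x$ has been multiplied by $d$, and put $\gamma=1-x/d$. If $\gamma\le\theta^{4/9}$, then Lemma~\ref{lem:sqrt} gives the required bound $O(\theta^{2/9})$. So assume $\gamma>\theta^{4/9}$. By \eqref{eq:goal}, it suffices to show $\tau(K^2)\lessapprox\theta^{2/3}/\gamma$.

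For $\abs\lambda\le(1+\theta/2)x$, the polynomial defining $K$ is at most
\[
\frac{2\theta z}{z-\lambda}\lesssim\min\Big\{1,\frac{\gamma}{1-\lambda/d}\Big\}.
\]
By Lemma~\ref{lem:sqrt}, this range contributes $O(\sqrt\gamma)$ to $K(v,v)$. By Lemma~\ref{lem:moments} and Cauchy--Schwarz, the remaining contribution to $K(o,o)$ has negligible expectation. So for a suitable $k\asymp\sqrt\gamma$, the complement of $T_0=\{v:K(v,v)\le k\}$ has negligible density. Then $\tau(K^2)\lesssim\Psi_2(T_0)$ by \eqref{eq:crude} and \eqref{eq:subadd}. As $K$ is positive semidefinite, $K(v,w)\le k$ for all $v,w\in T_0$.

Apply Lemma~\ref{lem:select} to $T_0$, and define $\pi$ and $g$ as before. With $\kappa=3-\delta$, every $w\in T'$ satisfies $\sum_{a\in T'}K(w,a)^\kappa\le k^{\kappa-p}t^p$. Since $k$ and $t$ lie in $[\theta,\theta^{-1}]$, Proposition~\ref{prop:triangle} gives
\[
\Psi_2(T_0)\lessapprox\Psi_2(T')\lessapprox\pi k^{1/2}t\lesssim\gamma^{1/4}\norm{f_T}_{L^1}.
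\]
The function $h=\sqrt{\deg}$ satisfies $Ah=dh$. So mass transport gives $\EE[h\,Af_T](o)=d\,\EE[hf_T](o)$, and hence $\gamma\norm{f_T}_{L^1}\lesssim\norm g_{L^1}$. Also $\Psi_p(T)\lesssim\Psi_2(T_0)$, as $k\lesssim1$. By Proposition~\ref{prop:flow},
\[
\Psi_2(T_0)\lessapprox\gamma^{-3/4}\norm g_{L^{2p}}\lessapprox\gamma^{-3/4}\theta^{1/2}\Psi_2(T_0)^{1/4}.
\]
Thus $\Psi_2(T_0)\lessapprox\theta^{2/3}/\gamma$.
\end{proof}

\subsection*{Connections to return probabilities}

\begin{proof}[Proof of Corollary~\ref{cor:return}]
Let $m=2n-1$. Since the $m$-th moment of $\mu_G$ is nonnegative,
\[
(d/\rho)^{2n}p_{2n}=\int(\lambda/\rho)^{2n}\,d\mu_G\le2\int_0^\rho(\lambda/\rho)^m\,d\mu_G=2\int_0^1m(1-\theta)^{m-1}\mu_G[(1-\theta)\rho,\rho]\,d\theta.
\]
This gives the upper bound. For $n\ge2$ the left side is $\gtrsim\mu_G[(1-1/n)\rho,\rho]$, so the lower bounds follow from Theorem~\ref{thm:lower}(a) and the tree. Finally, $\alpha(s)>1$ for $s<3/4$ and $\alpha(s)<1$ for $s>3/4$.
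\end{proof}

\begin{remark}
The same calculation applies to Theorem~\ref{thm:walk}. On any infinite connected unimodular random graph of bounded degree whose simple random walk has spectral radius $\wt\rho<1$, it gives $p_{2n}\le\wt\rho^{\,2n}n^{-2/3+o(1)}$. By Theorem~\ref{thm:lower}(a), no exponent larger than $2/3$ works for all such graphs.
\end{remark}

\section{Extremal graphs}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Finite graphs with trees attached were used by Alon and Wei \cite{AW} and by Dong and McKenzie \cite{DM} to plant finitely many eigenvalues in regular graphs. Here we need a positive density of them, with sharp control of their interaction.

Let $1/2<s\le1$, $\xi=q^{-s}$, and $\rho=\rho_s=\xi^{-1}+q\xi$. Note that $q\xi^2<1$. Constants may depend on $d$ and $s$.

A \emph{core} is a finite connected graph $C$ with degrees at most $d$, not all equal to $d$. Put $b(v)=d-\deg_Cv$, and let $\lambda(C,y)$ be the largest eigenvalue of $A_C+y\diag(b)$. A \emph{branch of depth $r$} is a complete $q$-ary tree with $r$ levels of vertices, in which each vertex of the last level carries $q$ half-edges. A \emph{block} is obtained from a core by joining each vertex $v$ to the roots of $b(v)$ new branches. We write $r(C)$ for the least depth of these branches.

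A graph is \emph{assembled from blocks} if it is obtained from disjoint blocks by pairing all half-edges, always between branches of equal depth, so that contracting the blocks gives a tree. Such a graph is infinite, connected, and $d$-regular.

\begin{lemma}[Interaction of traps]\label{lem:glue}
There are constants $c_0,r_0$, uniform for $s$ in compact subsets of $(1/2,1]$, such that the following holds with $\eta_r=c_0q^{-(2s-1/2)r}$. Suppose that $G$ is assembled from blocks and that every core has $r(C)\ge r_0$ and $\lambda(C,\xi+\eta_{r(C)})\le\rho$.
\begin{enumerate}
\item[(a)] We have $\norm{A_G}\le\rho$.
\item[(b)] Let $C$ be a core, let $\eta=\eta_{r(C)}$, and let $\varphi$ be the unit Perron vector of $A_C+(\xi+\eta)\diag(b)$. Then
\[
\sum_{v\in C}\mu_v[\rho-4\epsilon_C,\rho]\gtrsim1,\qquad\text{where }\epsilon_C=\rho-\lambda(C,\xi+\eta)+2\eta\sum_{v\in C}b(v)\varphi(v)^2.
\]
\end{enumerate}
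\end{lemma}

\begin{proof}
(a) As is usual for free operators (see \cite{Leh}), we bound the quadratic form by applying
\begin{equation}\label{eq:amgm}
2\psi(u)\psi(v)\le y\psi(u)^2+y^{-1}\psi(v)^2
\end{equation}
to every edge outside the cores. Root the tree of blocks. On an edge joining two branches of depth $r$, take $u$ in the parent block and $y=\xi+\sigma$, where $\sigma=q^{-r/2}$. In each branch, this gives every half-edge the value $\xi+\sigma$, except for at most one \emph{special} half-edge of value $1/(\xi+\sigma)$.

Working toward the core, give each branch vertex $v$ the value $y(v)=1/(\rho-\Sigma)$, where $\Sigma$ is the total value of its children or half-edges. Use $y=y(v)$ in \eqref{eq:amgm} for the edge from $v$ to its neighbor $u$ in the direction of the core. Then every branch vertex has total coefficient $\rho$. By the hypothesis on the cores, it suffices to show that all values are positive and that the root of a branch of depth $r$ has value at most $\xi+\eta_r$.

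Put the half-edges at height $0$ and the root at height $r$. A vertex at height $i$ that is not above the special half-edge has value $\xi+\sigma_i$, where $\sigma_0=\sigma$ and $\sigma_{i+1}=q\xi^2\sigma_i/(1-q\xi\sigma_i)$. So
\[
\sigma_i=(1+O(\sigma))\,\sigma(q\xi^2)^i,
\]
and $\sigma_r\lesssim q^{-(2s-1/2)r}$, as required.

Above the special half-edge, the value at height $i$ is $h_i/h_{i+1}$, where
\[
h_0=1,\qquad h_1=\xi+\sigma,\qquad h_{i+2}=\big(\xi+\xi^{-1}-(q-1)\sigma_i\big)h_{i+1}-h_i.
\]
Set $D_i=\xi^i(h_{i+1}-\xi h_i)$ and $U_i=\xi^{-i}(h_i-\xi h_{i+1})$. Then $D_0=\sigma$, $U_0\le1$, and
\[
D_{i+1}=D_i-(q-1)\sigma_i\xi^{i+1}h_{i+1},\qquad U_{i+1}=U_i+(q-1)\sigma_i\xi^{-i}h_{i+1}.
\]
Suppose inductively that $0<D_j\le\sigma$ for $j\le i$. From $\xi^{j+1}h_{j+1}=\xi^2\cdot\xi^jh_j+\xi D_j$ we get $0<\xi^{j+1}h_{j+1}\le\xi^{2j+2}+O(\sigma)$ for these $j$. Hence
\[
\sigma\ge D_{i+1}\ge\sigma\Big(1-\frac{(q-1)\xi^2}{1-q\xi^4}-O(\sigma)\Big)=\sigma\Big(\frac{(1-q\xi^2)(1+\xi^2)}{1-q\xi^4}-O(\sigma)\Big)\gtrsim\sigma
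\]
if $r_0$ is large. So all $h_i$ are positive, and $h_{r+1}\gtrsim\sigma\xi^{-r}$. Moreover,
\[
U_r\lesssim1+\sum_{i<r}\sigma(q\xi^2)^i(1+\sigma\xi^{-2i})\lesssim1+\sigma^2q^r\lesssim1.
\]
Therefore $h_r/h_{r+1}-\xi=\xi^rU_r/h_{r+1}\lesssim\xi^{2r}/\sigma=q^{-(2s-1/2)r}$.

(b) Extend $\varphi$ to a function $\psi$ on $G$ as follows. If $u$ is joined to $v\in C$ by a path of length $\ell$ whose only core vertex is $v$, set $\psi(u)=\xi^\ell\varphi(v)$. Set $\psi=0$ elsewhere. Since $q\xi^2<1$, we have $\norm\psi_2\lesssim1$.

The vertices of $C$ contribute $\rho-\lambda(C,\xi+\eta)+\eta\sum_vb(v)\varphi(v)^2$ to $\ang{\psi,(\rho-A_G)\psi}$. Any other vertex $u$ contributes $\xi\psi(u)^2$ if it is adjacent to another core, and zero otherwise. Consider the paths of length $\ell$ that leave $v\in C$ through a given branch of depth $r$ and end on first reaching another core. They have $\ell>2r$. There are at most $q^{\ell-r}$ of them, because their last $r$ steps lead straight to a core. So this branch contributes
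\[
\lesssim\varphi(v)^2\sum_{\ell>2r}q^{\ell-r}\xi^{2\ell}\lesssim q^{(1-4s)r}\varphi(v)^2,
\]
which is at most $\eta\varphi(v)^2$ if $r_0$ is large. Thus $\ang{\psi,(\rho-A_G)\psi}\le\epsilon_C$.

Let $\Pi$ be the spectral projection for $[\rho-4\epsilon_C,\rho]$. By (a), $\norm{\psi-\Pi\psi}_2\le1/2$. Regard $\varphi$ as a vector supported on $C$. Since $\ang{\varphi,\psi}=1$, we get $\ang{\Pi\varphi,\psi}\ge1/2$. Hence $\sum_{v\in C}\ang{1_v,\Pi1_v}\ge\norm{\Pi\varphi}_2^2\gtrsim1$.
\end{proof}

When building cores we allow loops, each adding $1$ to the degree and to the diagonal of $A_C$. They can be removed afterwards. Pass to a component of the cover with vertex set $V(C)\times\{0,1\}^d$ in which the $i$-th loop at a vertex flips the $i$-th coordinate and the other edges preserve all coordinates. This graph is simple and at most $2^d$ times larger. The Perron vector lifts, so $\lambda(C,y)$ and $\epsilon_C$ are unchanged.

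The next construction is modeled on Shearer's caterpillars \cite{She}.

\begin{lemma}[Tuning a trap]\label{lem:tune}
Let $1/2<s<1$. For every small $\zeta>0$ there is a core $C$ with $\abs C\lesssim\log(1/\zeta)$, $\sum_vb(v)\ge2$, and
\[
\zeta/\log^2(1/\zeta)\lesssim\rho-\lambda(C,\xi)\le2\zeta.
\]
\end{lemma}

\begin{proof}
We use three kinds of \emph{attachment} at a vertex, each taking up one of its $d$ units of degree. These are a vacancy, of value $\xi$; a loop, of value $1$; and a pendant vertex carrying one loop, of value $y^\circ=1/(\xi+\xi^{-1}-1)$. Note that $\xi<y^\circ<1$. The possible total values of $k$ attachments run from $k\xi$ to $k$, with gaps at most $\max\{y^\circ-\xi,1-y^\circ\}$. Let
\[
\bar y=\max\{y^\circ,\ 1+\xi-y^\circ,\ \rho-q\}<1.
\]

Take a path $v_0,\dots,v_m$. We choose $q$ attachments at $v_0$ and $q-1$ at each of $v_1,\dots,v_{m-1}$, with total value $a_j$ at $v_j$, together with numbers $y_j^*\in[\xi,\bar y]$, so that
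\[
\rho-\zeta=a_0+y_1^*\qquad\text{and}\qquad\rho-1/y_j^*=a_j+y_{j+1}^*\quad(1\le j<m).
\]
The left sides lie in $[d\xi,\rho]$ and $[q\xi,\rho-1]$, respectively, so it suffices to take each $a_j$ as large as possible subject to $y_{j+1}^*\ge\xi$. Leave $q$ vacancies at $v_m$. This defines $C$.

Set $y(v_m)=\xi$ and $y(v_j)=1/(\rho-a_j-y(v_{j+1}))$ for $1\le j<m$, and set $y=y^\circ$ at the pendant attachments. By downward induction, $\xi\le y(v_j)\le y_j^*$ and
\[
y_j^*-y(v_j)\le\bar y^2\big(y_{j+1}^*-y(v_{j+1})\big).
\]
So for some $m\lesssim\log(1/\zeta)$, the number $\zeta'=\rho-a_0-y(v_1)$ lies in $[\zeta,2\zeta]$. Writing $v^-$ for the neighbor of $v$ toward $v_0$, we have
\[
\ang{\psi,(\rho-A_C-\xi\diag(b))\psi}=\zeta'\psi(v_0)^2+\sum_{v\ne v_0}\frac{(\psi(v)-y(v)\psi(v^-))^2}{y(v)}.
\]
Choosing $\psi$ to make the sum vanish gives $\rho-\lambda(C,\xi)\le\zeta'$. Since all $y(v)\le1$, Cauchy--Schwarz along paths from $v_0$ shows that the form is at least $\zeta\norm\psi_2^2/\abs C^2$.
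\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) For each large $r$, let $C_r$ be the core given by Lemma~\ref{lem:tune} with $\zeta=r^3\eta_r$. Then $\lambda(C_r,\xi+\eta_r)\le\lambda(C_r,\xi)+d\eta_r\le\rho$. Form a block $B_r$ by giving one branch depth $r+1$ and the others depth $r$. We have $\abs{B_r}\lesssim rq^r$ and $\epsilon_{C_r}\lesssim r^3\eta_r$.

Take $\lfloor n/(r^2\abs{B_r})\rfloor$ copies of each $B_r$. For each depth, pair the half-edges uniformly at random, discarding one if their number is odd. As in the configuration model, these graphs converge locally, and the limit $(G,o)$ is unimodular. Its root is a uniform vertex of $B_r$, where $r$ has probability proportional to $r^{-2}$, and its blocks form a multitype Galton--Watson tree. So $G$ is assembled from blocks. Lemma~\ref{lem:glue} gives $\norm{A_G}\le\rho$ and
\[
\mu_G\big[\rho-O(r^3q^{-(2s-1/2)r}),\,\rho\big]\gtrsim r^{-3}q^{-r}\qquad\text{for all large }r.
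\]
This is the required bound. Each copy of $B_r$ has positive probability of having a copy of $B_{r+1}$ as a child. So almost surely $G$ contains blocks $B_r$ with arbitrarily large $r$, and $\norm{A_G}=\rho$.

(b) Let $r$ be large and $m=q^r$. Let $C$ be a path $v_1,\dots,v_m$, with loops added so that $b(v_m)=1$ and $b=0$ elsewhere. Then $d-A_C-y\diag(b)$ is the Laplacian of the path plus the potential $1-y$ at $v_m$. For $0\le y\le3/4$, a linear test function vanishing at $v_m$ shows that $0<d-\lambda(C,y)\lesssim m^{-2}$. Summing the eigenvalue equation for the unit Perron vector $\varphi$ gives
\[
(1-y)\varphi(v_m)=(d-\lambda(C,y))\sum_j\varphi(v_j)\lesssim m^{-3/2}.
\]
By the intermediate value theorem, some $s\in[3/4,1]$ satisfies $\lambda(C,\xi+\eta_r)=\rho_s$. Then $1-s\lesssim m^{-2}$, so $\eta_r\lesssim m^{-3/2}$. Give all branches depth $r$. The block has $O(m)$ vertices, and $\epsilon_C\lesssim m^{-9/2}$.

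Assemble copies of this block at random as in (a). By Lemma~\ref{lem:glue}, the resulting graph has spectral radius at most $\rho_s$, and it has mass $\gtrsim1/m$ within $O(m^{-9/2})$ of $\rho_s$. All constants here depend only on $d$. Choosing $m\asymp\theta^{-2/9}$ completes the proof.
\end{proof}

\section{Stationary random graphs}\label{sec:stationary}

Without unimodularity there is no trace, so the interlacing theorem of \cite{FHSZ} is not available. We use instead a deterministic bound on balls, together with a one-sided substitute for mass transport.

\begin{lemma}[Averaging over a ball]\label{lem:stationary}
Let $(G,o)$ be an infinite connected stationary random graph with degrees at most $\Delta$. For every invariant function $m$ with values in $[0,1]$ and every integer $r\ge1$,
\[
\EE\sum_{u\in B(o,r)}m(u)\ge\frac r\Delta\,\EE\,m(o).
\]
\end{lemma}

\begin{proof}
Given $(G,o)$, let $X_j$ be simple random walk from $o$, and let $\nu(v)=\eps\sum_{j\ge0}(1-\eps)^j\PP(X_j=v)$. By reversibility, at each vertex other than $o$ the positive function $\nu/\deg$ equals $1-\eps$ times its average over the neighbors. So from any $u\notin B(o,r)$ we can take $r$ steps along which it strictly increases. Thus $\nu(B(u,r))\ge r\nu(u)/\Delta$, and
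\[
\sum_v\nu(v)\sum_{u\in B(v,r)}m(u)\ge\frac r\Delta\Big(\sum_u\nu(u)m(u)-\nu(B(o,r))\Big).
\]
Take expectations and use stationarity. Since $G$ is infinite, the walk is not positive recurrent, so $\nu(B(o,r))\to0$ as $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stationary}]
Rescale so that $w_{\min}=1$, and let constants depend on $\Delta$ and $w_{\max}$. We may assume that $\theta$ is small and $x\le2\Delta w_{\max}$. Put
\[
\vartheta=\sqrt\theta,\qquad\ell=\lceil1/\vartheta\rceil,\qquad z=(1+2\vartheta)x,\qquad r=\lfloor c\log(1/\theta)\rfloor,\qquad m(u)=\mu_u[(1-\theta)x,x],
\]
where $c>0$ is a small constant. Call $v$ \emph{good} if the subgraph induced on $B(v,2\ell)$ has largest eigenvalue at most $(1+\vartheta)x$.

If $o$ is not good, then this eigenvalue, being at least $1$, exceeds $x$ by at least $\vartheta/2$. So the unit Perron vector of the ball has spectral mass $\gtrsim\vartheta$ in $(x,\infty)$ for $A_G$. Hence $\sum_{u\in B(o,2\ell)}\mu_u(x,\infty)\gtrsim\vartheta$. By stationarity, this sum has expectation at most $\Delta^{2\ell+1}e^{-1/\theta}$. So $o$ is good except with probability at most $e^{-1/(2\theta)}$.

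Now let $v$ be good, and let $H$ be the subgraph induced on $B(v,2\ell)$. Then $z>\norm{A_H}\ge1$. Let $R=(z-A_H)^{-1}$ and $R'=(z-A_{H-v})^{-1}$, the latter extended by zero. For $u\in B(v,r)$, closed walks of length $2\ell$ from $u$ stay in $H$. The even moments of $A_H/z$ decrease and the odd ones are nonnegative, so
\[
m(u)\lesssim\ang{1_u,(A_H/z)^{2\ell}1_u}\le\frac z\ell R(u,u)=\frac z\ell\Big(\frac{R(u,v)^2}{R(v,v)}+R'(u,u)\Big).
\]
The first term in parentheses sums over $u$ to at most $\norm R\le1/(\vartheta x)$. For the second, the Schur complement formula
\[
0<\frac1{R(v,v)}=z-\sum_{w,w'}A_H(v,w)R'(w,w')A_H(w',v)
\]
shows that $R'(w,w)\le z$ for each neighbor $w$ of $v$. If $u\ne v$, take $w$ on a geodesic from $v$ to $u$. Adding the geodesic from $w$ to $u$ at both ends of each closed walk at $u$ gives $R'(u,u)\le z^{2r-2}R'(w,w)\le z^{2r}$. Therefore
\[
\sum_{u\in B(v,r)}m(u)\lesssim1+\vartheta\Delta^{r+1}z^{2r}\lesssim1
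\]
if $c$ is small enough. Lemma~\ref{lem:stationary} now gives
\[
r\,\mu_G[(1-\theta)x,x]\lesssim1+\Delta^{r+1}e^{-1/(2\theta)}\lesssim1.\qedhere
\]
\end{proof}

\end{document}
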